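\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\hh{\hat{h}}
\def\dd{\mathsf{d}}
\def\uY{\underline{Y}}
\def\uZ{\underline{Z}}
\def\uQ{\underline{Q}}
\def\uq{\underline{q}}
\def\ve{\varepsilon}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}

\begin{document}

\title{Irrational central derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L'(E,1)$ is irrational for infinitely many elliptic curves $E/\QQ$ of analytic rank one, and that these numbers span an infinite-dimensional vector space over $\QQ$.
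\end{abstract}
\maketitle

\section{Introduction}\label{S1}

The central value of the $L$-function of an elliptic curve $E/\QQ$ is a rational multiple of the real period $\Omega(E)$, so by Schneider's theorem \cite{Sc} it is either zero or transcendental. When $L(E,s)$ has a \emph{simple} zero at $s=1$, the theorems of Gross--Zagier \cite[Thm. I.7.3]{GZ} and Kolyvagin \cite{Ko}, together with modularity \cite{BCDT}, say that $E(\QQ)$ has rank one and that
\begin{equation}\label{GZ}
L'(E,1)\in\QQ^{\times}\cdot\Omega(E)\,\hh(P)
\end{equation}
for any non-torsion $P\in E(\QQ)$. Here $\hh$ is the canonical height.

One expects this number to be transcendental as well, and Silverman has conjectured the same of $\hh(P)$ (see \cite[Conj. 1.1]{Ng}). But the height involves \emph{products} of periods of $1$-motives, which the theory of linear relations \cite{HW} does not reach. We know of no published proof that a single such $L'(E,1)$ is irrational. The nearest precedent is in dynamics, where Nguyen \cite{Ng} has produced $\QQ$-linearly independent canonical heights for polynomial maps. His argument uses B\"ottcher coordinates, and does not apply to the Latt\`es maps attached to elliptic curves.

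In this paper we settle the existence question within the family of congruent number curves $E_n:\,ny^2=x^3-x$. Fix $D\geq1$ and $\eta>0$. We show that for large $B$, \emph{at least $B^{1/2-\eta}$ squarefree $n\leq B$ have the property that $L(E_n,s)$ has a simple zero at $s=1$ and $L'(E_n,1)$ is not an algebraic number of degree $\leq D$}. The same holds for $L'(E_n,1)/\Omega(E_n)$ and for the regulator. Moreover, infinitely many of the $L'(E_n,1)$ satisfy no polynomial relation of degree $\leq D$ among themselves (Theorem \ref{main} and Corollary \ref{cor-main}).

The starting point is that the twist of $y^2=f(x)$ by $f(t)$ has a rational point $P_t$ with abscissa $t$, as in \cite{GM}. Its height varies real-analytically for large $t$, up to the contribution of the finite places; see \cite{Si1} for this phenomenon on general elliptic surfaces. The analytic part is built from $G$-functions of $1/t$, which solve inhomogeneous Picard--Fuchs equations. However, $\hh(P_t)$ also contains the logarithm of the numerator of $t$, and a quotient of a quasi-period by a period. Neither is the value of a $G$-function at $1/t$. We proceed as follows:
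\begin{itemize}[leftmargin={*}]
\item The offending terms are shared by the parameters $t,t+1,\ldots,t+J$, while the $G$-functions attached to these translates are algebraically independent. Eliminating the shared terms, we find that only boundedly many of the heights $\hh(P_{t+j})$ can be algebraic of bounded degree (Theorem \ref{blocks}). This holds for every $E/\QQ$.
\item The Diophantine input is Siegel's method for $G$-functions \cite{Sie}, as developed in \cite{Ga,Bo,CC,An}. We carry it out in full, since we need polynomial dependence on $J$ to save a power in the number of exceptions.
\item To reach $L$-functions, we exhibit a pattern of four primes on which the criterion of Tian, Yuan and Zhang \cite{TYZ} always gives analytic rank one. We count its occurrences with a theorem of Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT}. The idea of controlling the rank of such a twist by making four linear forms prime is due to Koymans and Pagano \cite{KP1,KP2}.
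\end{itemize}

The reader should be warned that we do not name a particular $n$ for which $L'(E_n,1)$ is irrational. Nor do we prove transcendence, since our estimates deteriorate with $D$. Complex multiplication plays no role in $\S\S$\ref{S2}--\ref{S3}, and the main argument is in $\S$\ref{S3}. Section \ref{S4} can be read on its own, and the two halves are combined in $\S$\ref{S5}.

Throughout, $H(a/v)=\max\{|a|,|v|\}$ for a reduced fraction, and $\hh(P)=\lim k^{-2}h(x(kP))$ with $h$ the absolute Weil height. We write $\dd_k:=\mathrm{lcm}\{1,\ldots,k\}$, and recall that $\dd_k\leq3^k$.

\section{Heights near the origin}\label{S2}

Let $E:\,y^2=f(x)=x^3+a_4x+a_6$ be an elliptic curve with $a_4,a_6\in\ZZ$ and discriminant $\Delta$. Let $\wp,\zeta,\sigma$ be the Weierstrass functions with $(\wp')^2=4f(\wp)$. Fix $t_1\geq1$ larger than the modulus of every root of $f$. For real $t\geq t_1$, put
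\[
y(t):=\sqrt{f(t)},\qquad z(t):=\int_t^{\infty}\frac{dx}{2\sqrt{f(x)}},\qquad P_t:=(t,y(t)),
\]
so that $\wp(z(t))=t$. The functions we need are
\[
u:=\frac{z}{y},\qquad w:=\frac{\zeta(z)}{y},\qquad\gamma:=-2\log\sigma(z).
\]
Since $z'=-1/(2y)$ and $\frac{d}{dt}\zeta(z)=t/(2y)$, they satisfy
\begin{equation}\label{ode}
u'=-\frac{f'}{2f}\,u-\frac{1}{2f},\qquad w'=-\frac{f'}{2f}\,w+\frac{t}{2f},\qquad\gamma'=w.
\end{equation}
For an integer $j\geq0$, define the translates
\[
u_j(t):=u(t+j),\qquad w_j(t):=w(t+j),\qquad\gamma_j(t):=\gamma(t+j)-\log t.
\]

\begin{lem}\label{height}
There is a real constant $\kappa=\kappa(E)$ such that, for every reduced fraction $t=a/v\geq t_1$ \textup{(}with $v>0$\textup{)} and every integer $j\geq0$,
\[
\hh(P_{t+j})-\log a-\gamma_j(t)-\kappa f(t+j)\,u_j(t)^2\;\in\;\sum_{p\mid\Delta}\QQ\log p .
\]
\end{lem}

\begin{proof}
We decompose $\hh(P_t)$ into local heights over $\QQ(y(t))$, as in \cite[Thms. VI.2.1, VI.3.2, VI.4.1, VI.4.2]{Si2}; our $\hh$ is twice the one used there. Each archimedean embedding sends $P_t$ to $\pm P_t$, so the archimedean places contribute
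\[
-2\log|\sigma(z)|+\mathrm{Re}\bigl(z\,\eta(z)\bigr)-\tfrac16\log|\Delta| ,
\]
where $z=z(t)$ and $\eta(\cdot)$ is the real-linear extension of the quasi-period map. As $z$ is real, $\eta(z)=\kappa z$ with $\kappa=\eta(\omega)/\omega$, where $\omega$ is the least positive real period.

The places over $p\nmid\Delta$ contribute $\log\max\{|t|_p,1\}$. Those over $p\mid\Delta$ contribute a rational multiple of $\log p$, as one sees after passing to an extension over which the reduction is good or split multiplicative. Hence
\[
\hh(P_t)\equiv\log v+\gamma(t)+\kappa f(t)u(t)^2\quad\text{modulo }\sum_{p\mid\Delta}\QQ\log p .
\]
Now replace $t$ by $t+j$, which has the same denominator $v$, and use $\log v+\log t=\log a$.
\end{proof}

\begin{lem}\label{series}
Let $0\leq j\leq J$. The functions $u_j,w_j,\gamma_j$ extend holomorphically to the region $|t|\geq t_1+2J$, including $\infty$, and are bounded there in terms of $f$ alone. For $K\geq1$, their coefficients of $t^{-k}$ with $k\leq K$ lie in $(4^K\dd_{2K}^2)^{-1}\ZZ$.
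\end{lem}

\begin{proof}
Write $(1+a_4t^{-2}+a_6t^{-3})^{-1/2}=\sum_{k\geq0}c_kt^{-k}=:\varphi$. This series converges for $|t|\geq t_1$, and $4^kc_k\in\ZZ$. We have $z=t^{-1/2}(1+O(t^{-2}))$, hence $\zeta(z)=t^{1/2}+O(t^{-3/2})$ and $\gamma=\log t+O(t^{-2})$. These estimates fix the constants of integration, and we obtain
\[
u=t^{-2}\varphi\sum_{k\geq0}\frac{c_k}{2k+1}t^{-k},\qquad w=t^{-1}\varphi\sum_{k\geq0}\frac{c_k}{1-2k}t^{-k}.
\]
Also $\gamma-\log t$ is the primitive of $w-1/t$ which vanishes at $\infty$. This proves the assertions for $j=0$, on $|t|\geq t_1$. In general, use $(t+j)^{-k}\in t^{-k}\ZZ[[1/t]]$ and $\gamma_j(t)=\gamma_0(t+j)+\log(1+j/t)$.
\end{proof}

\begin{lem}\label{indep}
For any finite set $S\subset\ZZ_{\geq0}$, the functions $\{u_j,w_j,\gamma_j\}_{j\in S}$ are algebraically independent over $\CC(t)$.
\end{lem}

\begin{proof}
Write $y_j,z_j,\zeta_j$ for $y$, $z$, $\zeta(z)$ evaluated at $t+j$, and set $F:=\CC(t,\{y_j\})$. It suffices to show that the $z_j,\zeta_j,\gamma_j$ are algebraically independent over $F$. We use Ostrowski's theorem \cite{Os}: if primitives of elements of a differential field of analytic functions (containing $\CC$) are algebraically dependent over that field, then some nontrivial $\CC$-linear combination of them lies in it.

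Suppose that $\sum(\alpha_jz_j+\beta_j\zeta_j)\in F$. Its derivative is $\sum(\beta_j(t+j)-\alpha_j)/(2y_j)$. The $f(t+j)$ are distinct monic squarefree cubics, so the $y_j$ belong to distinct characters of $\mathrm{Gal}(F/\CC(t))$. Projecting onto one of these characters, we see that $(\beta_jx-\alpha_j)\,dx/y$ is exact on $E$. Since $dx/y$ and $x\,dx/y$ form a basis of $H^1_{\mathrm{dR}}(E)$, we get $\alpha_j=\beta_j=0$. Thus the $z_j,\zeta_j$ are algebraically independent over $F$.

Next, $\gamma_j'=\zeta_j/y_j-1/t$ lies in $F_1:=F(\{z_j,\zeta_j\})$. Suppose that $G=\sum\beta_j\gamma_j\in F_1$. The $F$-linear derivations $\partial/\partial z_j$ and $\partial/\partial\zeta_j$ of $F_1$ commute with $d/dt$, because the $z_i'$ and $\zeta_i'$ lie in $F$. Applying them to $G'=\sum\beta_i(\zeta_i/y_i-1/t)$ gives
\[
\Bigl(\frac{\partial G}{\partial z_j}\Bigr)'=0,\qquad\Bigl(\frac{\partial G}{\partial\zeta_j}\Bigr)'=\frac{\beta_j}{y_j}=(-2\beta_jz_j)' .
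\]
So $\partial G/\partial z_j$ and $\partial G/\partial\zeta_j+2\beta_jz_j$ are complex constants. Equality of the mixed partial derivatives now forces $\beta_j=0$.
\end{proof}

\section{Blocks of heights}\label{S3}

It is convenient to allow finitely many arbitrary constants in our algebraic relations.

\begin{defn}
Let $V\subset\CC$ be a finite-dimensional $\QQ$-subspace containing $1$, and let $D\geq1$. A complex number is \emph{$(V,D)$-algebraic} if it is a root of a nonzero polynomial of degree $\leq D$ with coefficients in $V$.
\end{defn}

The letter $V$ will always denote such a subspace, and $V^k$ the $\QQ$-span of the products of $k$ of its elements. The $(\QQ,D)$-algebraic numbers are just the algebraic numbers of degree $\leq D$. The main result of this section is the following.

\begin{thm}\label{blocks}
Given $E$, $V$, $D$ and $\ve>0$, there are constants $m,C\geq1$ with this property. If $J\geq2$ is an integer and $t_0$ is a rational number with
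\begin{equation}\label{far}
t_0\geq\max\{J^C,\,H(t_0)^{\ve}\},
\end{equation}
then fewer than $m$ of the indices $j\in\{0,\ldots,J\}$ give a $(V,D)$-algebraic height $\hh(P_{t_0+j})$.
\end{thm}

We shall deduce it from a specialization of Lemma \ref{indep}. For a fixed set of translates, this is an instance of the classical theorems on values of $G$-functions \cite{Ga,Bo,CC}.

\begin{prop}\label{values}
Given $E$, integers $m,D\geq1$ and $\ve>0$, there is a constant $C$ with this property. Let $J\geq2$, let $S\subset\{0,\ldots,J\}$ have $m$ elements, and let $t_0\in\QQ$ satisfy \eqref{far}. Then no nonzero polynomial over $\QQ$ of total degree $\leq D$ vanishes at the $3m$ numbers $\{u_j(t_0),w_j(t_0),\gamma_j(t_0)\}_{j\in S}$.
\end{prop}

\subsection{Proof of Proposition \ref{values}}

For $N\geq D$, put
\[
M:=\binom{N+3m}{3m},\qquad M':=M-\binom{N-D+3m}{3m}.
\]
Since $M'/M\to0$ as $N\to\infty$, we can fix $N$, depending only on $m,D,\ve$, so that
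\begin{equation}\label{choice}
(3m+2)M'\leq\ve\,(M-\tfrac52).
\end{equation}
Let $\uY$ be the column vector of the $M$ monomials of degree $\leq N$ in $\{u_j,w_j,\gamma_j\}_{j\in S}$, with first entry $1$. By \eqref{ode}, it satisfies a linear system $\uY'=\Gamma\uY$ such that $\Pi\cdot\Gamma$ has entries in $\QQ[t]$, where $\Pi(t):=t\prod_{j\in S}f(t+j)$. By Lemma \ref{indep}, the entries of $\uY$ are linearly independent over $\CC(t)$.

Write $t_0=a/v$ in lowest terms with $v>0$, and put $\rho:=t_1+2J$. Taking $C$ large, we may assume that $t_0\geq2\rho+2$; in particular $H(t_0)=a$. An even integer $n$ will tend to infinity while everything else stays fixed. The letter $c$ denotes positive constants, not always the same, which depend \emph{only on $f$, $m$ and $N$}. The constants implied by $O$ and $\ll$ may depend on everything except $n$ and the choices made from it.

\subsubsection*{Step 1: The auxiliary function}
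By Lemma \ref{series} and Cauchy's inequality, the coefficients of $t^{-k}$ ($k\leq Mn$) in the entries of $\uY$ have a common denominator $\leq e^{cn}$ and have absolute value $\leq J^{cn}$. Set $\nu:=(M-\frac32)n$. We look for a nonzero row vector $\uQ\in\ZZ[t]^M$ of degree $\leq n$ such that
\[
R:=\uQ\cdot\uY=O(t^{-\nu})\quad\text{at }\infty .
\]
This amounts to $(M-\frac12)n$ linear equations in $M(n+1)$ unknowns. By Siegel's lemma there is a solution whose coefficients are $\leq J^{cn}$ in absolute value.

The maximum principle, applied to $t^{\nu}R$ on $|t|\geq\rho$, gives $|R(t)|\leq J^{cn}|t|^{-\nu}$ in that region. On the circle $|t-t_0|=1$ we have $|t|\geq t_0/2$, and so
\begin{equation}\label{small}
\bigl|R^{(k)}(t_0)/k!\bigr|\leq J^{cn}\,t_0^{-\nu}\qquad(k\geq0).
\end{equation}

\subsubsection*{Step 2: Independent linear forms}
Define $\uQ_0:=\uQ$ and $\uQ_{k+1}:=\uQ_k'+\uQ_k\Gamma$, so that $(\uQ\cdot\uZ)^{(k)}=\uQ_k\cdot\uZ$ for every solution $\uZ$ of the system. Put $\uq_k:=\uQ_k(t_0)/k!\in\QQ^M$. We claim that \emph{$\uq_0,\ldots,\uq_{n-1}$ span $\QQ^M$ when $n$ is large}.

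Let $r$ be the rank of the vectors $\uQ_k$ over $\CC(t)$; then $\uQ_0,\ldots,\uQ_{r-1}$ are independent. We apply Shidlovskii's lemma \cite[Ch. 3, $\S$5]{Sh} in the variable $1/t$. It states that, since the entries of the solution $\uY$ are linearly independent over $\CC(t)$,
\[
\mathrm{ord}_{\infty}(t^{-n}\uQ\cdot\uY)\leq rn+c_0
\]
with $c_0$ independent of $n$ and $\uQ$. The left side is at least $(M-\frac12)n$. So $r=M$ for large $n$, and $W:=\det(\uQ_0,\ldots,\uQ_{M-1})$ is not zero.

The function $\Pi^{M^2}W$ is a polynomial. Replacing the first column of the matrix by $(R^{(k)})_{k<M}$ does not change the determinant, so at infinity
\[
W=O\bigl(t^{(M-1)n-\nu+O(1)}\bigr)=O\bigl(t^{n/2+O(1)}\bigr).
\]
Consequently $\mathrm{ord}_{t_0}W\leq n/2+O(1)$.

If the claim fails, there is a solution $\uZ$ near the ordinary point $t_0$, with $\uZ(t_0)\neq0$, such that $\uQ\cdot\uZ$ vanishes to order $\geq n$ at $t_0$. Cramer's rule then gives $\mathrm{ord}_{t_0}W\geq n-M+1$, which is impossible for large $n$.

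\subsubsection*{Step 3: Denominators}
For $j\in S$ let $T_j:=t_0+j\leq2t_0$ and $f_j:=v^3f(T_j)$, a positive integer $\leq ca^3$. Put
\[
b:=4a\prod_{j\in S}f_j\leq ca^{3m+1},
\]
and use the local variable $\xi$ defined by $t=t_0+b\xi$. We have $f(T_j+b\xi)/f(T_j)\in1+4\xi\ZZ[\xi]$, so its inverse square root $\psi_j$ lies in $\ZZ[[\xi]]$. Solving the translates of \eqref{ode} with arbitrary initial values $u_j^{\circ},w_j^{\circ},\gamma_j^{\circ}$ at $t_0$ gives
\begin{align*}
u_j&=\psi_j\Bigl(u_j^{\circ}-\frac{bv^3}{2f_j}\int_0^{\xi}\psi_j\,d\xi\Bigr),\\
w_j&=\psi_j\Bigl(w_j^{\circ}+\frac{bv^3}{2f_j}\int_0^{\xi}(T_j+b\xi)\,\psi_j\,d\xi\Bigr),\\
\gamma_j&=\gamma_j^{\circ}+b\int_0^{\xi}w_j\,d\xi-\log\Bigl(1+\frac{bv}{a}\,\xi\Bigr).
\end{align*}
The numbers $b/(2f_j)$, $vT_j$ and $b/a$ are integers. Hence for $k<n$, the coefficients of $\xi^k$ in these series are affine forms in the initial values with coefficients in $\dd_n^{-2}\ZZ$.

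Let $\sum_k\Gamma_k(t-t_0)^k$ be the fundamental matrix of $\uZ'=\Gamma\uZ$ with $\Gamma_0=I$. Taking monomials in the three formulas above, we find that $b^k\dd_n^{2N}\Gamma_k$ is an integer matrix for $k<n$. Also $\Gamma_k=O(1)$ uniformly in $k$, because $\Gamma$ has no pole in $|t-t_0|\leq1$. Now
\[
\uq_k=\sum_{i\leq k}\frac{\uQ^{(i)}(t_0)}{i!}\,\Gamma_{k-i},
\]
and the vectors $\uQ^{(i)}(t_0)/i!$ have denominator dividing $v^n$ and size $\leq J^{cn}t_0^n$. Therefore the vectors $\uq_k^*:=v^nb^n\dd_n^{2N}\uq_k$ ($k<n$) are \emph{integral}. Using $vt_0=a$, $v\leq a$ and \eqref{small}, we get
\begin{equation}\label{sizes}
\|\uq_k^*\|\ll J^{cn}a^{(3m+2)n},\qquad|\uq_k^*\cdot\uY(t_0)|\leq J^{cn}a^{(3m+2)n}\,t_0^{-\nu}.
\end{equation}

\subsubsection*{Step 4: The determinant}
Suppose that a nonzero integer polynomial of degree $\leq D$ vanishes at our $3m$ numbers. Multiplying it by the monomials of degree $\leq N-D$ yields $M-M'$ linearly independent integer vectors orthogonal to $\uY(t_0)$. They do not depend on $n$. By Step 2, we can complete them by $M'$ of the $\uq_k^*$ to the rows of a nonsingular integer matrix.

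Replace the first column of this matrix by the product of the matrix with $\uY(t_0)$. The determinant does not change, and \eqref{sizes} gives
\[
1\ll\bigl(J^{cn}a^{(3m+2)n}\bigr)^{M'}\,t_0^{-\nu}.
\]
Take $n$-th roots and let $n\to\infty$. By $a\leq t_0^{1/\ve}$ and \eqref{choice},
\[
t_0^{M-3/2}\leq J^c\,a^{(3m+2)M'}\leq J^c\,t_0^{M-5/2}.
\]
Thus $t_0\leq J^c$, contradicting \eqref{far} once $C>c$. \qed

\subsection{Proof of Theorem \ref{blocks}}

Enlarge $V$ so that it contains $\kappa$ and the $\log p$ for $p\mid\Delta$, and put $m:=\dim_{\QQ}V+1$. Choose an integer $k$ so large that
\begin{equation}\label{count}
(k+1)^{2m}>(2mk+1)^{m-1}D^m(3k+1)^m .
\end{equation}
Let $C\geq1$ be given by Proposition \ref{values} for $m$, the degree $2mk$, and $\ve$. We may assume that $2^C\geq t_1$.

Suppose that $\theta_j:=\hh(P_{t_0+j})$ is $(V,D)$-algebraic for all $j$ in a set $S$ of $m$ indices. Let $\lambda_j\in V\setminus\{0\}$ be the leading coefficient of a polynomial which witnesses this. Induction on $i$ shows that $\lambda_j^i\theta_j^i\in\sum_{l<D}V^i\theta_j^l$. Since $1\in V$, it follows that
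\begin{equation}\label{reduce}
\lambda_j^k\,\theta_j^i\in\sum_{l<D}V^k\theta_j^l\qquad(0\leq i\leq k).
\end{equation}

Write $t_0=a/v$ in lowest terms, and let $U:=V+\QQ\log a$. This space is spanned by $1$ and $m-1$ further numbers, so $\dim U^i\leq(i+1)^{m-1}$. By Lemma \ref{height},
\[
\gamma_j(t_0)\in\theta_j+U+U\,u_j(t_0)^2,
\]
with the \emph{same} space $U$ for all $j$. Consider the $(k+1)^{2m}$ products
\[
\prod_{j\in S}\lambda_j^k\,u_j(t_0)^{\alpha_j}\gamma_j(t_0)^{\beta_j}\qquad(0\leq\alpha_j,\beta_j\leq k).
\]
Expanding and using \eqref{reduce}, we see that all of them lie in the sum of the spaces
\[
U^{2mk}\prod_{j\in S}\theta_j^{l_j}u_j(t_0)^{i_j}\qquad(0\leq l_j<D,\ \ 0\leq i_j\leq3k).
\]
By \eqref{count}, the products are linearly dependent over $\QQ$. Cancelling $\prod\lambda_j^k$ leaves a nonzero polynomial relation of degree $\leq2mk$ among the $u_j(t_0)$ and $\gamma_j(t_0)$, contrary to Proposition \ref{values}. \qed

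\subsection{From heights to $L$-functions}

For $t\in\QQ$ with $f(t)\neq0$, let $d(t)$ be the squarefree integer in $f(t)\,\QQ^{\times2}$. The point $P_t$ corresponds to a rational point, of the same canonical height, on the twist $E_{d(t)}:\,d(t)y^2=f(x)$.

\begin{cor}\label{density}
Given $E$, $V$, $D$ and $0<\ve<1$, there is $\delta>0$ with this property. Uniformly for positive integers $v\leq X^{1-\ve}$, all but $O(X^{1-\delta})$ of the positive integers $a\leq X$ prime to $v$ give a parameter $t=a/v$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\hh(P_t)$ is not $(V,D)$-algebraic; and
\item if $L(E_{d(t)},s)$ has a simple zero at $s=1$, then $L'(E_{d(t)},1)$ is not $(V,D)$-algebraic.
\end{enumerate}
\end{cor}

\begin{proof}
Put $\Omega:=\Omega(E)$ and $V_1:=\sum_{i=0}^DV^2\,\Omega^{2i}\supset V$. Let $m,C$ be given by Theorem \ref{blocks} for $V_1$, $2D$ and $\ve/2$. We may assume that $X$ is large, and set $J:=\lfloor X^{\ve/2C}\rfloor$.

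Discard the $a\leq X^{1-\ve/2}$. The remaining $t=a/v$ exceed $X^{\ve/2}$, so they satisfy \eqref{far} with $\ve/2$ in place of $\ve$. In each residue class modulo $v$, they can be cut into at most $X/(vJ)+2$ blocks of the form $t_0,t_0+1,\ldots,t_0+i$ with $i\leq J$. So $\hh(P_t)$ is $(V_1,2D)$-algebraic for at most $m(X/J+2v)$ of them. With $\delta:=\ve/2C$, we have excluded $O(X^{1-\delta})$ values of $a$ in all, and the others satisfy (a).

For such an $a$, the point $P_t$ is not torsion, since $\hh(P_t)\neq0$. Also $d=d(t)>0$, so $\Omega(E_d)\in\QQ^{\times}\Omega/\sqrt d$. In the situation of (b), formula \eqref{GZ} therefore reads $L'(E_d,1)=\mu\,\Omega\,\hh(P_t)$ with $\mu^2\in\QQ^{\times}$. Suppose that this number is a root of a nonzero polynomial $\Phi$ of degree $\leq D$ over $V$. Then $\hh(P_t)$ is a root of $\Phi(\mu\Omega x)\Phi(-\mu\Omega x)$, which is a nonzero polynomial of degree $\leq2D$ over $V_1$. This has been excluded.
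\end{proof}

\section{Four primes}\label{S4}

From now on $f(x)=x^3-x$, and $E_n$ is the curve $ny^2=x^3-x$. To use Corollary \ref{density}(b), we need enough parameters of analytic rank one to outnumber the exceptions.

\begin{defn}
A pair of primes $(p,q)$ is \emph{admissible} if $p\equiv7$ and $q\equiv3\pmod 8$, and if $p_{\pm}:=p\pm36q$ are both (positive) primes. We then put $n(p,q):=q\,p_-\,p\,p_+$.
\end{defn}

For instance, $(239,3)$ is admissible. For any admissible pair we have $p_{\pm}\equiv3\pmod8$, the four primes are distinct, and $n(p,q)\equiv5\pmod 8$. Moreover $f(p/36q)=p_-pp_+/(36q)^3$, so that
\begin{equation}\label{twist}
d(p/36q)=n(p,q).
\end{equation}

Let $g(d)$ denote the order of $2\,\mathrm{Cl}(\QQ(\sqrt{-d}))$. We shall use two known criteria.
\begin{itemize}[leftmargin={*}]
\item (Tian--Yuan--Zhang \cite[Thm. 1.2]{TYZ}) Let $n\equiv5\pmod8$ be positive and squarefree. Then $L(E_n,s)$ has a simple zero at $s=1$ if the sum
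\begin{equation}\label{tyz}
\sum_{n=d_0d_1\cdots d_l}\ \prod_{i=0}^lg(d_i)
\end{equation}
is odd.\footnote{Their theorem shows that an invariant $\mathcal{L}(n)$ is then nonzero, which by its definition means that the order of vanishing is at most one. The root number is $-1$.} The sum runs over unordered factorizations with $l\geq0$, all $d_i>1$, and $d_i\equiv1\pmod8$ for $i>0$.
\item (R\'edei--Reichardt \cite{RR}) The number $g(d)$ is even if and only if the discriminant of $\QQ(\sqrt{-d})$ is a product $D_1D_2$ of two fundamental discriminants $\neq1$, such that every prime factor of $D_1$ splits in $\QQ(\sqrt{D_2})$ and every prime factor of $D_2$ splits in $\QQ(\sqrt{D_1})$.
\end{itemize}

\begin{prop}\label{rankone}
If $(p,q)$ is admissible and $n=n(p,q)$, then $L(E_n,s)$ has a simple zero at $s=1$.
\end{prop}

\begin{proof}
For distinct prime factors $\ell,\ell'$ of $n$, write $\ell\to\ell'$ if $\leg{\ell'}{\ell}=1$. All four primes are $3$ modulo $4$, so exactly one of $\ell\to\ell'$ and $\ell'\to\ell$ holds. Since $p_{\pm}\equiv p\pmod q$, reciprocity gives
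\[
\leg{q}{p_-}=\leg{q}{p}=\leg{q}{p_+}=:\chi .
\]
Furthermore,
\[
\leg{p}{p_-}=\leg{36q}{p_-}=\chi,\qquad\leg{p_+}{p}=\leg{36q}{p}=\chi,\qquad\leg{p_-}{p_+}=\leg{-72q}{p_+}=\chi,
\]
where the last equality uses $p_+\equiv3\pmod8$. So if $\chi=1$, we have a cycle $p_-\to p\to p_+\to p_-$, and each of these three primes points to $q$. If $\chi=-1$, all six arrows are reversed.

Let $d\mid n$ have two or four prime factors, so that the discriminant of $\QQ(\sqrt{-d})$ is $-4\prod_{\ell\mid d}(-\ell)$. Write $D_1=\prod_{\ell\in I}(-\ell)$, for a nonempty set $I$ of prime factors of $d$ with complement $I^c$. The R\'edei--Reichardt conditions at $2$, at $I^c$ and at $I$ become:
\begin{enumerate}[label=(\roman*)]
\item $I$ contains an even number of the primes $q,p_-,p_+$;
\item each element of $I^c$ points to an even number of elements of $I$;
\item each element of $I$ points to an odd number of elements of $I^c$.
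\end{enumerate}
Thus $g(d)$ is even exactly when some $I$ satisfies (i)--(iii).

If $d$ is a product of two of $q,p_-,p_+$, then (i) forces $I^c=\emptyset$ and (iii) fails. So $g(d)$ is odd. If $d=p\ell$ with $\ell\in\{q,p_-,p_+\}$, then (i) forces $I=\{p\}$. So $g(p\ell)$ is odd if and only if $\ell\to p$.

Now let $d=n$. Condition (i) leaves three cases.
\begin{itemize}[leftmargin={*}]
\item $I=\{p\}$. Then (ii) fails, since one of $p_{\pm}$ points to $p$.
\item $I$ consists of two of $q,p_-,p_+$. If $q\in I$, then (iii) fails at $q$, which points to none or both of the elements of $I^c$. If $I=\{p_-,p_+\}$, then (ii) fails at $p$.
\item $I^c=\{\ell\}$ with $\ell\neq p$. Then (ii) and (iii) hold exactly when the other three primes all point to $\ell$, that is, when $\ell=q$ and $\chi=1$.
\end{itemize}
Hence $g(n)$ is even if $\chi=1$ and odd if $\chi=-1$.

The only divisors $>1$ of $n$ which are $1$ modulo $8$ are the three products of two of $q,p_-,p_+$. So the sum \eqref{tyz} is congruent modulo $2$ to
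\[
g(n)+\#\bigl\{\ell\in\{q,p_-,p_+\}:\ \ell\to p\bigr\}.
\]
This is $0+1$ if $\chi=1$, and $1+2$ if $\chi=-1$. In both cases it is odd.
\end{proof}

In view of \eqref{far}, we need pairs in which $q$ is smaller than $p$ by a power.

\begin{lem}\label{primes}
Fix $0<\ve<\frac18$. For large integers $X$, the number of admissible pairs with $8X<p\leq17X$ and $q\leq9X^{1-\ve}$ is $\gg X^{2-\ve}(\log X)^{-4}$.
\end{lem}

\begin{proof}
We use the following case of \cite[Thm. 1.7]{MSTT}. Let $X^{5/8+\ve}\leq X_1\leq X^{1-\ve}$. Let $\phi_1,\ldots,\phi_4$ be integral affine forms on $\ZZ^2$, with bounded and pairwise independent linear parts and with constant terms $O(X)$. Suppose they are positive on $\mathcal{B}:=(X,X+X_1]^2$. Then, uniformly in the forms,
\[
\sum_{\underline{n}\in\mathcal{B}\cap\ZZ^2}\ \prod_{i=1}^4\Lambda(\phi_i(\underline{n}))=\Bigl(\prod_{\ell}\beta_{\ell}+o(1)\Bigr)X_1^2 .
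\]
Here $\Lambda$ is the von Mangoldt function, and $\beta_{\ell}$ is $(1-1/\ell)^{-4}$ times the proportion of $(\ZZ/\ell\ZZ)^2$ on which no $\phi_i$ vanishes.

Take $X_1=\lfloor X^{1-\ve}\rfloor$. For each $0\leq k<\lfloor X/X_1\rfloor$, apply this to the four forms
\[
p=8(n_1+kX_1)+7,\qquad q=8(n_2-X)+3,\qquad p-36q,\qquad p+36q .
\]
We have $\beta_2=16$, $\beta_3=\frac94$, and $\beta_{\ell}=(1-3/\ell)(1-1/\ell)^{-3}$ for $\ell\geq5$. The product of these is a positive constant. Different $k$ give disjoint ranges for $p$, and the total over all $k$ is $\gg XX_1$. Only $O(X^{1/2}X_1+XX_1^{1/2})$ pairs involve a proper prime power, and each pair has weight $O((\log X)^4)$.
\end{proof}

\section{Congruent number curves}\label{S5}

We can now prove the results announced in the introduction.

\begin{thm}\label{main}
Let $V\subset\CC$ be a finite-dimensional $\QQ$-subspace containing $1$, let $D\geq1$, and let $\eta>0$. For all large $B$, there are at least $B^{1/2-\eta}$ positive squarefree integers $n\leq B$ such that $L(E_n,s)$ has a simple zero at $s=1$ and $L'(E_n,1)$ is not $(V,D)$-algebraic.
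\end{thm}

\begin{proof}
Fix $0<\ve<\min\{\eta,\frac18\}$, put $X=\lfloor B^{1/4}\rfloor$, and consider the pairs of Lemma \ref{primes}. For large $B$, they have $q<p_-<p<p_+$, so distinct pairs give distinct integers $n(p,q)$. These integers are $O(X^{4-\ve})$, hence at most $B$. By Proposition \ref{rankone}, each $E_{n(p,q)}$ has analytic rank one.

For each $q$, apply Corollary \ref{density} with $v=36q$ and $a=p$, and with $17X$ and $\ve/2$ in place of $X$ and $\ve$. By \eqref{twist}, the derivative $L'(E_{n(p,q)},1)$ is $(V,D)$-algebraic for only $O(X^{1-\delta})$ values of $p$. Summing over $q$, we lose $O(X^{2-\ve-\delta})$ pairs out of $\gg X^{2-\ve}(\log X)^{-4}$. For large $B$, more than $B^{1/2-\eta}$ remain.
\end{proof}

\begin{cor}\label{cor-main}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Fix $D\geq1$ and $\eta>0$. For large $B$, there are at least $B^{1/2-\eta}$ positive squarefree $n\leq B$ such that $E_n$ has analytic rank one and none of the numbers
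\[
L'(E_n,1),\qquad L'(E_n,1)/\Omega(E_n),\qquad\mathrm{Reg}(E_n/\QQ)
\]
is algebraic of degree $\leq D$. In particular, all three are irrational.
\item There are squarefree integers $n_1<n_2<\cdots$, with each $E_{n_k}$ of analytic rank one, which have the following property. For every $D$, the numbers $\{L'(E_{n_k},1)\}_{k\geq D}$ satisfy no nonzero polynomial relation over $\QQ$ of total degree $\leq D$. In particular, $1,L'(E_{n_1},1),L'(E_{n_2},1),\ldots$ are linearly independent over $\QQ$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Put $\Omega=\Omega(E_1)$. By \eqref{GZ}, the squares of the second and third numbers are nonzero rational multiples of $L'(E_n,1)^2/\Omega^2$. So if any of the three is algebraic of degree $\leq D$, then $L'(E_n,1)$ is $(V,2D)$-algebraic for $V=\sum_{i=0}^D\QQ\,\Omega^{-2i}$. Now apply Theorem \ref{main}.

(b) Choose $n_k>n_{k-1}$ inductively so that $\theta_k:=L'(E_{n_k},1)$ is not $(V_k,k)$-algebraic, where $V_k$ is spanned by the monomials of degree $\leq k$ in $\theta_1,\ldots,\theta_{k-1}$. Suppose that $\theta_D,\ldots,\theta_k$ satisfy a nonzero relation of degree $\leq D$, with $k$ minimal. View it as a polynomial in $\theta_k$. Its coefficients lie in $V_k$, and by minimality they are not all zero. This contradicts the choice of $n_k$.
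\end{proof}

\begin{rem}
Corollary \ref{density} holds for every $E/\QQ$. To obtain infinitely many twists of $E$ with irrational central derivative, it would therefore suffice to show, for one $\ve>0$, that $E_{d(a/v)}$ has analytic rank one for a proportion $X^{-o(1)}$ of the coprime pairs $a\leq X$, $v\leq X^{1-\ve}$. The $2$-converse theorem announced in \cite{OA} would reduce this to a question about Selmer groups in a polynomial family. We have not used that result, and we leave the case of general $E$ open.
\end{rem}

\end{document}
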